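\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\T}{\mathbb T}
\newcommand{\co}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\se}{\mathsf e}
\newcommand{\st}{\mathsf t}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Nm}{\mathrm{Nm}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\hgt}{\mathrm{ht}}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[subsection]
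\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{BigThm}{Theorem}
\newtheorem{BigCor}[BigThm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Hyp}[BigThm]{Hypothesis}
\renewcommand{\theBigThm}{\Alph{BigThm}}
\renewcommand{\labelenumi}{(\alph{enumi})}

\begin{document}

\title{A second derivative formula on Shimura surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Gross-Zagier theorem for the compact Shimura surfaces attached to a quadratic extension $F/k$ of totally real fields, with arbitrary level and ramification. Let $\pi$ be the base change to $F$ of a Hilbert newform of weight two whose central character cuts out $F$, and suppose that $L(1/2,\pi)=0$. We show that CM cycles have a canonical height with respect to every $\pi$-isotypic line bundle. The square of this height is an explicit multiple of the \emph{second} central derivative of the $L$-function of $\pi$ over the CM field. As a corollary we obtain a height formula for the central derivative of a newform with quadratic nebentypus.
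\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a totally real field with adele ring $\A$, and let $F/k$ be a totally real quadratic extension with character $\eta$. Fix a real place $\iota$ of $k$ and a quaternion algebra $B_0$ over $k$ which splits at $\iota$ and at no other real place. We require $B=B_0\otimes_kF$ to be a division algebra; this is automatic if $k\ne\Q$. The group $G=B^\times/F^\times$, regarded as an algebraic group over $k$, defines a tower of smooth projective surfaces $X_U$ over $k$ with
$$
X_U(\C)=G(k)\backslash(\C\smallsetminus\R)^2\times G(\A_f)/U .
$$
Let $K\subset B$ be a CM quadratic extension of $F$, with character $\eta_K$. The torus $T=K^\times/F^\times\subset G$ determines a zero cycle $Y_K$ of CM points, which we normalize to have degree one.

When $k=\Q$ these are, up to finite covers, the surfaces studied by Howard \cite{Ho1,Ho2}. He intersects CM cycles with a Shimura curve on an integral model, finds the Fourier coefficients of a Hilbert modular form of weight $3/2$, and proposes that this should lead to a Gross-Zagier theorem. His plan needs the modularity of a generating series of codimension two cycles, and it ends with a Rankin integral which is not known to have an Euler product. A second line of work \cite{BY,HY,BKY,AGHM} fixes the CM cycle and varies the curve. There the height is the derivative of a Petersson product against the restriction of a Hilbert Eisenstein series. Those formulas either restrict the ramification or hold only modulo logarithms of bad primes, and the relation of the Petersson product to a Langlands $L$-function is raised as a problem in \cite{BKY}.

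We prove an exact Gross-Zagier theorem for these surfaces, in terms of a standard $L$-function. Let $\sigma$ be a cuspidal representation of $\GL_2(\A)$ of parallel weight two and central character $\eta$. Its base change $\pi$ to $F$ is cuspidal with trivial central character. These are the representations which carry divisor classes on $X_U$; compare \cite{HLR,FlH}. As $\sigma\otimes\eta\cong\overline\sigma$,
\begin{equation}\label{factor}
L(s,\pi_K)=L(s,\pi)L(s,\pi\otimes\eta_K),\qquad L(s,\pi)=L(s,\sigma)L(s,\overline\sigma).
\end{equation}
Let $\cP$ be the part of $\varinjlim_U\Pic(X_U)\otimes\C$ on which the Hecke operators act as on $\pi$. If $\kappa_U$ is the canonical class of $X_U$, then
$$
(\cL,\cL')=-\frac{\cL\cdot\overline{\cL'}}{\kappa_U\cdot\kappa_U}
$$
is a positive definite $G(\A_f)$-invariant hermitian form on $\cP$. The following is assumed throughout.

\begin{Hyp}\label{Hyp}
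The extension $K/k$ is not biquadratic, and $L(1/2,\pi)=0$.
\end{Hyp}

The surface $X_U$ has trivial Albanese variety and the nonzero classes in $\cP$ are not numerically trivial, so there is no N\'eron-Tate height to use. In \S\ref{S:heights} we replace it by a height built from metrics which are generalized eigenvectors for the Hecke operators. Such metrics exist at every level. They need not be unique, but we show that under Hypothesis \ref{Hyp} the resulting height of $Y_K$ does not depend on them. We obtain a canonical linear functional $\hgt_K:\cP\to\C$.

\begin{BigThm}\label{BT}
For every $\cL\in\cP$ and every sufficiently large finite set $S$ of places of $k$,
$$
|\hgt_K(\cL)|^2=\frac{\zeta_F^S(2)\cdot (L^S)''(1/2,\pi_K)}{8\,L^S(1,\eta_K)\,L^S(1,\pi,\Ad)}\int_{T_S}(t\cL,\cL)\,dt .
$$
Here the superscript removes the Euler factors above $S$, the open subgroup $T_S\subset T(\A)$ is $\prod_{v\in S}T(k_v)\times\prod_{v\notin S}T(\co_v)$, and $dt$ is Tamagawa measure.
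\end{BigThm}

This has the shape of Waldspurger's formula \cite{Wal} for the central value and of the Gross-Zagier formula \cite{GZ,YZZ} for the first derivative. In all three the order of the derivative is the dimension of the Shimura variety. Over function fields this pattern is a theorem of Yun-Zhang \cite{YZ}, and Theorem \ref{BT} is a number field counterpart of their formula with two legs. If $F$ is replaced by $k\times k$, the surface becomes a product of curves and the height becomes the pairing of two Heegner points studied in \cite{GKZ}.

The Gross-Zagier formula and its extensions, including the recent \cite{Liu}, concern a zero forced by a root number $-1$. Nothing forces the zero in Hypothesis \ref{Hyp}, and $\sigma$ is not self-dual.

\begin{BigCor}\label{BC}
Let $\sigma$ be any cuspidal representation of parallel weight two over a totally real field $k$, with central character of order two and $L(1/2,\sigma)=0$. After a real quadratic base change if $k=\Q$, there are $B_0$, $K$ and $\cL$ for which Theorem \ref{BT} expresses $|L'(1/2,\sigma)|$ as a nonzero multiple of $|\hgt_K(\cL)|$. In particular the zero of $L(s,\sigma)$ is simple if and only if $\hgt_K\neq0$.
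\end{BigCor}

The corollary applies, for instance, to any elliptic curve over $\Q$ twisted by a Dirichlet character of order four, whenever the central value vanishes. We should also say what is not proved. Our argument uses the factorization (\ref{factor}), so it does not treat the second derivative of an arbitrary form. It constructs no rational points. It also avoids, and does not settle, the modularity conjectured in \cite{Ho1}.

The proof follows the second line of work above. Once it is averaged over $T$, the Petersson product becomes a sum of two Euler products, one for $\sigma$ and one for $\overline\sigma$. The unfolding behind this appears in \cite{KP,HsY}; see also \cite{Li} for the coherent case. Our local identities are modelled on \cite{Ich,MV}. At places of good reduction we use the calculations of \cite{BKY,AGHM}, and our comparison of archimedean Green functions is in the spirit of \cite{ES}.

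The main new work concerns the places of bad reduction, where we have no regular model and compute no intersection multiplicities. We construct Hecke equivariant models by blowing up, separate the special curves from the CM points by the Hodge-Tate period map, and recognize what remains as a toric period on a definite quaternion algebra. That period vanishes by Waldspurger's formula. The use of degenerate Schwartz functions and Hecke projectors comes from \cite{YZZ,LL}, and the second half of Lemma \ref{Lem:vanish} is a variant of the universal norm arguments of \cite{Nek}.

\subsection{Notation}

Algebraic groups over $k$ carry Tamagawa measure, factored by means of gauge forms, and $[H]=H(k)\backslash H(\A)$. An average is always taken with total mass one. We use the standard additive character $\psi$ of $\A$, and set
$$
n(b)=\begin{pmatrix}1&b\\&1\end{pmatrix}\qquad d(c)=\begin{pmatrix}1&\\&c\end{pmatrix}\qquad \mathbf w=\begin{pmatrix}&1\\-1&\end{pmatrix}.
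$$
The set $S$ consists of all places of $k$ above a finite set of places of $\Q$ containing $2,3,\infty$. It is large enough that all fields, algebras, lattices, gauge forms and vectors in sight are unramified outside it, and it may be enlarged at any time. Its set of finite places is $S_f$. Levels $U=\prod U_v$ are hyperspecial outside $S$. Let $\T^S$ be the spherical Hecke algebra of $G(\A^S)$, and let $\mathfrak m\subset\T^S$ be the maximal ideal attached to $\pi$. The local components of $\sigma$ and $\pi$ are tempered \cite{Bla}.

\section{A Shimura surface and its special cycles}

\subsection{Special divisors}

Let $b\mapsto b^c$ be the Galois involution of $B=B_0\otimes F$ and let $b\mapsto\bar b$ be the main involution. The reduced norm $Q$ makes
$$
V=\{x\in B: x^c=\bar x\}
$$
an anisotropic quadratic space over $k$ with discriminant character $\eta$. It has signature $(2,2)$ at $\iota$ and $(4,0)$ at the other real places. The action $x\mapsto bx\bar b^c$ identifies $G$ with $\mathrm{GSO}(V)/\mathbb G_m$; write $\nu$ for the similitude. The domain $(\C\smallsetminus\R)^2$ becomes the space $\cD$ of isotropic lines $z\subset V\otimes_\iota\C$ with $(z,\bar z)\ne0$.

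Let $\cV$ be the quotient of $(V\smallsetminus0)\times\mathbb G_m$ by the relation $(x,u)\sim(cx,c^{-2}u)$. The group $G$ acts by $h(x,u)=(hx,\nu(h)^{-1}u)$ and preserves the function $Q(x,u)=uQ(x)$. Let $\cS_v$ be the space of functions on $V_v\times k_v^\times$ which respect this relation and are Schwartz functions of $x$. For $v\notin S$ let $\varphi_v^0$ be the characteristic function of the classes meeting $\Lambda_v\times\co_v^\times$, where $\Lambda_v$ is the self-dual lattice defining $U_v$. Let $\cS$ be the restricted tensor product over the finite places.

For totally positive $a\in k$ and $U$-invariant $\varphi\in\cS$, the divisors
$$
\sum_{\xi=(x,u)\in\cV(k),\ Q(\xi)=a}\varphi(h^{-1}\xi)\cdot\{z: z\perp x\}
$$
on $\cD\times\{h\}$ descend to a \emph{special divisor} $Z(a,\varphi)$ on $X_U$, defined over $k$. For other $a\ne0$ set $Z(a,\varphi)=0$. Its components are images of Shimura curves for the stabilizers of the $\xi$. Hence, if the $U$-torsor $X=\varprojlim X_{U'}\to X_U$ is restricted to the normalization of a component, then
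\begin{equation}\label{monodromy}
\text{an open subgroup of the monodromy group fixes some }\xi\in\mathrm{supp}(\varphi),
\end{equation}
and $Q(\xi)=a$.

\begin{Lem}\label{Lem:pic}
The representation $\cP$ of $G(\A_f)$ is zero or irreducible. A smooth function on $X_U(\C)$ which is killed by a power of $\mathfrak m$ is zero.
\end{Lem}

\begin{proof}
By Matsushima's formula $H^1(X_U(\C),\C)=0$, so $\Pic(X_U)\otimes\C$ injects into $H^{1,1}$. In the limit the $\pi$-part of $H^{1,1}$ is zero or the sum of two copies of an irreducible representation, consisting of the forms of types $dz_1d\bar z_2$ and $d\bar z_1dz_2$. Complex conjugation acts on $X_U(\C)$ by $[z,h]\mapsto[\bar z,h]$ \cite{MS}. It exchanges the two copies and acts on $\cP$ by $-1$, which proves the first claim. The Hecke operators are self-adjoint, so by strong multiplicity one a function as in the second claim lies in the Jacquet-Langlands transfer of $\pi$. The discrete series has no vector of weight zero.
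\end{proof}

\subsection{CM points}\label{SS:CM}

The preimage of $T$ in $\mathrm{GSO}(V)$ spans a subalgebra $M\subset\mathrm{End}(V)$. As $K/k$ is not biquadratic, the Galois group permutes its four weights transitively. So $M$ is a CM field, the reflex field of $K$ over $k$; compare \cite{HY,BKY}. Let $E$ be its maximal totally real subfield and let $\chi$ be the character of $M/E$. Then $V$ is a line over $M$, and $Q=\Tr_{E/k}\circ q$ for a unique hermitian form $q$. The norm one torus $M^1=\SO(V,q)$ maps isogenously to $T$, so that
\begin{equation}\label{induced}
\mathrm{Ind}_E^k\chi\cong\mathrm{Ind}_F^k\eta_K .
\end{equation}
Comparing discriminants gives $\chi|_{\A^\times}=\eta$.

Choose an $M$-eigenline $z_0\in\cD$ with $(z_0,\bar z_0)<0$. It defines an embedding $M\subset\bar k\subset\C$ and a point $P=[z_0,1]\in X(\bar k)$. By the reciprocity law an idele $s$ of $M$ acts on $P$ as translation by $(s/\bar s)^{\pm1}\in M^1(\A_f)$. We define $Y_K$ to be the average, in $X_U$, of the points $Pt$ with $t\in T(\A_f)$ and of their conjugates over $k$. No nonzero vector of $V$ is orthogonal to $z_0$, so no translate of $P$ lies on a special divisor.

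Let $v$ be a finite place of $k$ above a prime $p$. An embedding $\tau:\bar k\to\bar k_v$ determines a place $w$ of $E$, and we use it to regard $P$ as a point over $\bar k_v$. Call $\tau$ \emph{supersingular} if $w$ does not split in $M$.

\begin{Lem}\label{Lem:Galois}
The points $Pg\in X_U(\bar k_v)$ with $g\in G(\A_f^p)$ have bounded ramification over $k_v$. Moreover:
\begin{enumerate}
\item If $\tau$ is supersingular, they are all defined over one finite extension of $k_v$.
\item Otherwise there is a $\beta\in M^1(k)$ of infinite order and an element of the Weil group of $k_v$, of nonzero valuation, which acts on $P$ modulo $U_p$ as the image of $\beta$ in $T(\A_f^p)$.
\end{enumerate}
\end{Lem}

\begin{proof}
The local Weil group of $M$ acts through $M^1(E_w)\subset G(k_v)$. Its inertia subgroup has compact image, and in case (a) the whole group does. In case (b) it surjects onto $M^1(E_w)$. Take $\beta=b/\bar b$, where $b$ generates a power of one prime above $w$. As $P\beta=P$, the element acting by $\beta_w^{-1}$ also acts by the part of $\beta$ away from $w$. That part lies in a compact group. After replacing $\beta$ by a power, its remaining components above $p$ lie in $U_p$.
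\end{proof}

\begin{Lem}\label{Lem:ordinary}
Suppose $\tau$ is not supersingular. Let $\cX$ be a projective model of $X_U$ over the integers of a finite extension of $k_v$. Suppose that the covers obtained by shrinking $U$ at some place $v'\nmid p$ extend to finite \'etale covers of $\cX$. Then no point $Pg$ with $g\in G(\A_f)$ specializes into the closure of a special divisor.
\end{Lem}

\begin{proof}
The fundamental group of a normal scheme is a quotient of that of its generic point. So (\ref{monodromy}) shows that at a closed point of such a closure a power of Frobenius fixes an element of $\cV(k_{v'})$. At the specialization of $Pg$ a power of Frobenius is conjugate to $\beta^n$ with $n\ne0$. But $\beta^nx=\pm x$ forces $x=0$, since $\beta^{2n}-1\in M^\times$.
\end{proof}

\subsection{Integral models}\label{SS:models}

For $v\notin S$ we use the smooth projective canonical model of \cite{Kis,Mad}. For $v\in S_f$ we use an auxiliary moduli problem, in the manner of Deligne and Carayol.

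Let $H$ be $B$, viewed as a hermitian plane over $K$ by means of right multiplication and the reduced norm. Then $\mathrm{GU}(H)/K^\times=G$. A choice of CM type at the places of $F$ not above $\iota$ lifts our Shimura datum to $\mathrm{GU}(H)$. Fix an $\co_K$-lattice $H_0\subset H$. From now on we assume that, for each prime $p$ below $S$, the group $U_p$ is torsion free and is the image of the principal congruence subgroup of some level $p^r$ for $H_0$. Such levels are cofinal.

\begin{Prop}\label{Prop:model}
Let $v\in S_f$ lie above $p$. Over the integers of a finite extension $k'$ of $k_v$, the surface $X_U$ has a normal projective flat model $\cX$ with the following properties.
\begin{enumerate}
\item The normalization $\widetilde\cX$ of $\cX$ in the prime-to-$S$ tower is a pro-\'etale $U^S$-torsor, and the action of $G(\A^S)$ extends to it.
\item If the preimage in $\widetilde\cX$ of a finite set of closed points is stable under $G(\A^S)$, then all points of this preimage are defined over one finite field.
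\item If $\tau$ is supersingular, there are a totally definite quaternion algebra $B'\supset K$ over $F$, with group $G'=B'^\times/F^\times$, and an isomorphism $G'(\A_f^p)\cong G(\A_f^p)$ which is the identity on $T$, with the following property. For each $n$, if $\gamma\in G'(k)$ is close enough to $1$ at $p$, then $P\gamma g\equiv Pg \pmod{p^n}$ in $\cX$ for all $g\in G(\A_f^p)$.
\end{enumerate}
\end{Prop}

\begin{proof}
Consider the moduli problem over $\co_{k'}$ of tuples $(A,\lambda,\mu^p,\mu_p)$. Here $A$ is an abelian scheme with $\co_K$-action up to prime-to-$p$ isogeny, $\lambda$ is a quasi-polarization inducing complex conjugation on $K$, $\mu^p$ is a $K$-linear similitude from $H(\A_f^p)$ to the rational Tate module with multiplier in $(F\otimes_k\A_f^p)^\times$, and $\mu_p:H_0/p^rH_0\to A[p^r]$ is $\co_K$-linear. At each small finite level this is a disjoint union of quasi-projective schemes, and the transition maps are finite \'etale. Take the components of the generic fiber on which $H_1(A)$ has the type of our Shimura datum and $\mu_p$ comes from a similitude. Let $\mathcal M$ be the normalization of their closure.

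The components of $\mathcal M$ are projective. Indeed, $\dim A=[K:\Q]$, so a degeneration of $A$ would be totally toric. Its Tate modules and Lie algebra would make $H$ isotropic at every place, whereas $B$ is a division algebra.

The group $\Gamma=F_+^\times\times\A_{K,f}^\times$ acts by rescaling $\lambda$ and by Serre's tensor construction, and it commutes with $\mathrm{GU}(H)(\A_f^p)$. The complex uniformization shows that the quotient of the generic fiber at finite level is $X_U$. It also shows that there are finitely many orbits of components, and that the stabilizer of a component acts on it through a finite group. Set $\cX=\mathcal M/\Gamma$.

For a geometric point of $\mathcal M$, let $I$ be the group of $K$-linear self-quasi-isogenies of $A$ which preserve $\lambda$ up to $F^\times$, modulo $K^\times$. It is compact at infinity, and $I(k)$ injects into $B_{\mathfrak l}^\times/F_{\mathfrak l}^\times$ for every prime $\mathfrak l\nmid p$ of $F$. An element of $U^S$ which fixes a geometric point of $\widetilde\cX$ comes from an element of $I(k)$ which lies in $U^p$ and is bounded at $p$. This element has finite order, so it is trivial. This proves (a).

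In (b) we may define $A$ and all its endomorphisms over a finite field. As the Hecke orbit is finite, $I(k)$ is cocompact in $\PGL_2(F_{\mathfrak l})$ for $\mathfrak l$ not above $S$. It centralizes the Frobenius of $A$, and a nontrivial semisimple element does not have cocompact centralizer. So Frobenius is trivial in $I(k)$, and therefore fixes the whole fiber of $\widetilde\cX$.

In (c) let $(A,\lambda,\mu^p,\mu_p)$ lift $P$. By Lemma \ref{Lem:Galois}, a power of the Frobenius of the reduction of $A$ lies in $K$. Tate's theorem then shows that the group $I$ of the reduction is a group $G'$ as in the statement, the isomorphism being induced by $\mu^p$. By Drinfeld's rigidity lemma, an element $\gamma\in B'^\times$ close to $1$ at $p$ lifts to a prime-to-$p$ quasi-isogeny of $A$ modulo $p^n$ which is trivial on $A[p^r]$. Hence $(A,\lambda,\mu^pg,\mu_p)$ and $(A,c\lambda,\gamma\mu^pg,\mu_p)$ are congruent modulo $p^n$ for some $c\in F_+^\times$. These tuples lift $Pg$ and $P\gamma g$. Passing to the normalization changes $n$ by a bounded amount, because there are finitely many $\Gamma$-orbits of components.
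\end{proof}

\section{Canonical heights}\label{S:heights}

\subsection{N\'eron functions}

\begin{Prop}\label{Prop:blowup}
For $v\in S_f$ there is a normal projective model $\cX_v$, satisfying part (a) of Proposition \ref{Prop:model}, on which every divisor of $X_U$ extends to a Cartier divisor with rational coefficients.
\end{Prop}

\begin{proof}
Call a construction on $\cX$ \emph{equivariant} if its pullback to $\widetilde\cX$ is stable under $G(\A^S)$. Blowing up the reduced singular locus and normalizing commutes with \'etale maps, so it is equivariant. Apply Lipman's theorem \cite{Lip} at the finitely many singular points of codimension two. After finitely many steps we obtain $f:\cX_1\to\cX$ such that the singular locus of $\cX_1$ has image a finite set $R$ of closed points. The set $R$ is equivariant, and the exceptional divisors provide an equivariant $f$-ample bundle $\co(1)$. By Proposition \ref{Prop:model}(b), after an unramified extension of $k'$ every point of $\widetilde\cX$ above $R$ is rational over the residue field of $k'$.

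Choose effective divisors $D_i$ spanning $\Pic(X_U)\otimes\Q$. The ideals of their closures in $\cX_1$ are invertible off $f^{-1}(R)$. Let $J$ be the product of their first Fitting ideals. It is cosupported over $R$, and on any model where $J$ becomes invertible the $D_i$ extend to Cartier divisors. Choose $m$ so that $\co(m)$ and $J(m)$ are relatively generated by sections. Set $\mathcal F=f_*\co(m)$, and choose $n$ so that $f_*J(m)\supset\mathfrak m_y^n\mathcal F$ near each $y\in R$.

For each $y\in R$ there are only finitely many subsheaves $\mathcal N$ between $\mathfrak m_y^n\mathcal F$ and $\mathcal F$. Each defines an ideal on $\cX_1$, the image of $(f^*\mathcal N)(-m)$. Let $J'$ be the product of all these ideals. Then $J$ divides $J'$. Moreover $J'$ is equivariant, because $\widetilde\cX\to\cX$ induces isomorphisms on the infinitesimal neighborhoods of the points above $R$. Take for $\cX_v$ the normalized blowup of $J'$.
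\end{proof}

Divisors now have complex coefficients. For finite $v$, a \emph{Green function} for a divisor $D$ on $X_U$ is a function on $(X_U\smallsetminus D)(\bar k_v)$ obtained as follows. Extend $D$ to a Cartier divisor on a projective flat model over a finite extension of $k_v$, and apply $-\log|\cdot|_v$ to its local equations. Here $|\cdot|_v$ extends the normalized absolute value of $k_v$. For infinite $v$, a Green function differs locally from $-\log|\cdot|$ of an equation by a smooth function. Hecke operators act on Green functions by summing over translates. To see that the sum is again a Green function, form it on a Galois cover and pass to the quotient of a Galois stable model. Call a function \emph{trivial} if it is constant on each geometric component.

\begin{Def}
Let $D$ have class in $\cP$. A Green function for $D$ is a \emph{N\'eron function} if, after enlarging $S$, it is killed by a power of $\mathfrak m$ modulo trivial functions and linear combinations of the functions $\log|f|_v$, with $f$ a rational function on $X_U$.
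\end{Def}

N\'eron functions exist at every place. If $v$ is infinite, take a Green function with harmonic curvature. If $v\notin S$, take the function $\Xi_{D,v}$ defined by the closure of $D$ in the smooth model. The map $D\mapsto\Xi_{D,v}$ commutes with the prime-to-$p$ Hecke operators, and vertical divisors give trivial functions. If $v\in S_f$, let $\mathcal G_v$ be the $\T^S$-module of Green functions coming from $\cX_v$. Its quotient $\overline{\mathcal G}_v$ by the functions $\log|f|_v$ is finite dimensional and surjects onto $\Pic(X_U)\otimes\C$. Its generalized eigenspace for $\mathfrak m$ therefore surjects onto $\cP^U$.

\subsection{The height of a CM cycle}

Fix $v\in S_f$ and $\tau:\bar k\to\bar k_v$, and let
$$
\cC=P\cdot G(\A^S)\subset X_U(\bar k_v).
$$
By weak approximation for $T$, this set is also $P\cdot T(\A_f)G(\A^S)$. If $\tau$ is supersingular, then $\cC$ has compact closure by Lemma \ref{Lem:Galois}. In that case we call a function on $\cC$ \emph{tame} if it extends to a locally constant function on the closure. For other $\tau$ we call a function \emph{tame} if it takes finitely many values and is invariant under an open subgroup of $\Gal(\bar k_v/k_v)$. A Green function for the zero divisor is tame. In the second case this holds because a vertical Cartier divisor takes bounded values, which lie in a discrete group by the bound on ramification.

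\begin{Lem}\label{Lem:vanish}
If a tame function $\Xi$ is killed by a power of $\mathfrak m$, then the average of $\Xi(Pt)$ over $t\in[T]$ is zero.
\end{Lem}

\begin{proof}
Suppose $\tau$ is supersingular. By Proposition \ref{Prop:model}(c), the function $g\mapsto\Xi(Pg)$ on $G(\A^S)$ is left invariant under $G'(k)\cap U'_S$ for some compact open subgroup $U'_S$ of $\prod_{S_f}G'(k_v)$. By weak approximation it extends to a function on $G'(k)\backslash G'(\A_f)/U'_SU^S$, whose value at $t\in T(\A_f)$ is $\Xi(Pt)$. This automorphic form lies in the Jacquet-Langlands transfer of $\pi$. Its period over $T$ vanishes by \cite{Wal}, since $L(1/2,\pi_K)=0$.

Now suppose $\tau$ is not supersingular. We show that $\Xi(Pt)=0$ for each $t\in T(\A^S)$. Choose a prime $\mathfrak l$ of $F$, not above $S$ and inert in $K$, with $F_{\mathfrak l}=\Q_\ell$. Consider the function $g\mapsto\Xi(Ptg)$ on the tree of $\PGL_2(F_{\mathfrak l})$. By Lemma \ref{Lem:Galois}(b) it is invariant under a power of $\beta$, chosen so that its other components lie in $U$. That power has infinite order, so it topologically generates an open subgroup of the compact one dimensional group $K_{\mathfrak l}^\times/F_{\mathfrak l}^\times$.

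It follows that, beyond any vertex far enough from the origin, the function depends only on the distance $n$ from that vertex. For large $n$ the sequence of its values satisfies a recurrence whose characteristic polynomial is a power of $\ell X^2-a_{\mathfrak l}X+1$, where $a_{\mathfrak l}$ is the Hecke eigenvalue of $\pi$. The roots have absolute value $\ell^{-1/2}$, so the sequence tends to zero. As it takes finitely many values, it is eventually zero. The function on the tree thus has finite support. But $T_{\mathfrak l}-a_{\mathfrak l}$ is injective on functions of finite support.
\end{proof}

Choose a Hecke operator $\se$ which acts by $1$ on $\pi$ and kills all trivial functions. For any prime $\mathfrak l$ of $F$ not above $S$ one may take
\begin{equation}\label{e}
\se=\frac{(\Nm\,\mathfrak l+1)^2-T_{\mathfrak l}^2}{(\Nm\,\mathfrak l+1)^2-a_{\mathfrak l}^2}.
\end{equation}
Given $\cL\in\cP$, choose a divisor $D$ in its class and N\'eron functions $\Xi_v$ for $D$, with $\Xi_v=\Xi_{D,v}$ for almost all $v$. Define
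\begin{equation}\label{height}
\hgt_K(\cL)=\sum_v(\se\,\Xi_v)(Y_K).
\end{equation}
This is the Arakelov height, relative to $k$, of a translate of $Y_K$ which has degree zero on every geometric component. By the product formula we may move $D$ in its class so that each term is defined.

\begin{Prop}
The number $\hgt_K(\cL)$ depends only on $\cL$.
\end{Prop}

\begin{proof}
Fix $\se$. After moving the divisors, two choices differ by N\'eron functions $\Xi_v$ for the zero divisor, almost all of them zero. Once $S$ is large, $\se\,\Xi_v$ is killed by a power of $\mathfrak m$. So $(\se\,\Xi_v)(Y_K)=0$. At finite places this is Lemma \ref{Lem:vanish}. At infinite places it is Lemma \ref{Lem:pic}, applied to the conjugates of $X_U$, which are surfaces of the same kind \cite{MS}. If $\se'$ is a second operator, then $(\se'D,\se'\Xi_v)$ is another choice for $\cL$. Hence $\se$, $\se\se'$ and $\se'$ all give the same number. Independence of $U$ follows by pullback.
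\end{proof}

\section{Theta series and Eisenstein series}

\subsection{Theta lifts}

Let $\Delta_v=k_v^\times/k_v^{\times2}$, each point having mass $1/2$, and let $\Delta$ be the restricted product. Then $\Delta_k=k^\times/k^{\times2}$ is a lattice of covolume one in $\Delta$. In the coordinates $g\,d(c)$ we have
$$
\int_{\PGL_2(\A)}=\int_\Delta\int_{\SL_2(\A)}\qquad\text{and}\qquad \int_{[\PGL_2]}=2\int_{\Delta/\Delta_k}\int_{[\SL_2]}.
$$
The similitude maps both $G(\A_f)$ and $T(\A_f)$ onto the kernel of $\eta$ in $\Delta/\Delta_k$. For $T$ this holds because $\nu=\Nm_{K/k}$ and $F$ is the only quadratic extension of $k$ inside $K$.

Let $G^*\subset\mathrm{Res}_{E/k}\GL_2$ be the subgroup with determinant in $\mathbb G_m$. As in \cite{Wal,YZZ}, the group $G^*(k_v)$ acts on $\cS_v$. The subgroup $\SL_2(E_v)$ acts on $\varphi(\cdot,u)$ by the Weil representation of $(V_v,uq)$, and
$$
r(d(c))\varphi(x,u)=|c|^{-1}\varphi(x,c^{-1}u).
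$$
This action commutes with $T(k_v)$, and its restriction to $\GL_2(k_v)$ commutes with $G(k_v)$. It preserves the pairing $\langle\varphi,\varphi'\rangle=\int_{\Delta_v}\int_{V_v}\varphi\overline{\varphi'}\,d_ux\,du$, where $d_ux$ is self-dual for $uQ$. The unramified theta correspondence for this pair is base change \cite{Ral,Rob}. Thus for each $\st\in\T^S$ there is a spherical Hecke operator $\st'$ on $\GL_2(\A^S)$, acting on $\sigma$ as $\st$ acts on $\pi$, with
\begin{equation}\label{Hecke}
\st\cdot\textstyle\bigotimes_{v\notin S}\varphi_v^0=r(\st')\bigotimes_{v\notin S}\varphi_v^0 .
\end{equation}

We complete $\varphi\in\cS$ at each real place by the Gaussian $e^{-2\pi uQ(x)}\mathbf 1_{u>0}$ on a \emph{positive definite} space. The resulting collection of local spaces is incoherent. There is one exception to this convention. In the theta series
$$
\theta(g,\varphi)(z,h)=\frac12\sum_{u\in\Delta_k}\sum_{x\in V}r(g)\varphi(h^{-1}(x,u)),\qquad g\in\GL_2(\A),
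$$
we use at $\iota$ the Kudla-Millson form of $(V_\iota,uQ)$, extended by zero from the part of $\cD$ where $u(z,\bar z)<0$.

This is a closed $(1,1)$-form on $X_U(\C)$, automorphic of weight two in $g$. Suppose $\det g_\infty$ is totally positive, and let $W_a(g_\infty)$ be the weight two function corresponding to $e^{2\pi i\Tr(a\mathbf z)}$ on the product of upper half planes. By \cite{KM}, the $a$-th Fourier coefficient $\theta_a$ represents $W_a(g_\infty)Z(a,r(g_f)\varphi)$ for $a\ne0$. The coefficient $\theta_0$ represents a trivial function times $\kappa_U$, and it vanishes if $r(g_f)\varphi(0,\cdot)=0$. For $f\in\sigma$ of weight two let $\Theta(\varphi,f)$ be the class of
$$
\int_{[\PGL_2]}\theta(g,\varphi)\overline{f(g)}\,dg .
$$
By (\ref{Hecke}) it is killed by $\mathfrak m$. As $\se$ fixes it and kills the class of $\theta_0$, it lies in $\cP$.

For the rest of this section $(\varphi,f)$ and $(\varphi',f')$ are pairs of pure tensors. Factor the Petersson product on $\sigma$ so that the factors outside $S$ are $1$, and set
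$$
R_v(\varphi)=\int_{\PGL_2(k_v)}\langle r(g)\varphi_v,\varphi'_v\rangle\overline{\langle gf_v,f'_v\rangle}\,dg .
$$

\begin{Prop}\label{Prop:Rallis}
We have
$$
\big(\Theta(\varphi,f),\Theta(\varphi',f')\big)=\frac{L^S(1,\sigma,\Ad\otimes\eta)}{8\,\zeta_k^S(2)\,\zeta_F^S(2)}\prod_{v\in S}R_v(\varphi).
$$
The classes $\Theta(\varphi,f)$ span $\cP$.
\end{Prop}

\begin{proof}
Let $\Theta_1(\varphi,f)$ be the usual Kudla-Millson lift of $f|_{\SL_2}$ to the Shimura variety of $\SO(V)$, formed with $\varphi(\cdot,1)$. Let $\omega$ be the tautological bundle there, so that $\kappa_U$ pulls back to $2\omega$. We use the geometric Siegel-Weil formula for the anisotropic space $V$ \cite{Ku1}. It says that the intersection of two Kudla-Millson series is $\omega^2$ times the restriction to $\SL_2\times\SL_2$ of a genus two Siegel Eisenstein series at $s=1/2$. The section is the one attached to $\varphi\otimes\overline{\varphi'}$ and the Gaussians. The doubling identity \cite{PSR} therefore gives
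$$
\frac{\Theta_1(\varphi,f)\cdot\overline{\Theta_1(\varphi',f')}}{\omega^2}=-\int_{\SL_2(\A)}\langle r(g)\varphi(\cdot,1),\varphi'(\cdot,1)\rangle\,\overline{\langle gf,f'\rangle}_{[\SL_2]}\,dg .
$$
The sign is the product of the Weil indices of the incoherent collection. The Euler product is summed by analytic continuation, and its factor outside $S$ is $L^S(1,\sigma,\Ad\otimes\eta)/\zeta_k^S(2)\zeta_F^S(2)$.

Unfolding the sum over $u$ shows that the pullback of $\Theta(\varphi,f)$ by $[z,h_1]\mapsto[z,h_1h]$ is
$$
\int_\Delta\Theta_1\big(r(d(c))h\varphi,\ d(c)f\big)\,dc .
$$
The normalized intersection number on $X_U$ is the average over $h$ of those of the pullbacks. Insert the previous formula, and replace the two variables $c,c'$ by $\nu(h)c,\nu(h)c'$. The operator $r(d(\nu(h)))h$ preserves the pairing of the functions $\varphi(\cdot,1)$. So $h$ survives only in the Petersson product, which becomes an integral over $[\SL_2]d(\nu(h))$. The average of this integral over $h$ is $\frac12\int_{[\PGL_2]}(1+\eta\circ\det)$. This is half of the Petersson product, as $\sigma\not\cong\sigma\otimes\eta$. The integrals over $g$ and $c$ now combine into one over $\PGL_2(\A)$, and the integral over $c'$ supplies the one over $u$. Since $\kappa_U^2$ pulls back to $4\omega^2$, the formula follows.

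If $\cP\ne0$, then $\sigma_v$ is square integrable wherever $V_v$ is anisotropic. So at each finite place some constituent of $\sigma_v|_{\SL_2}$ has a nonzero theta lift to some $(V_v,uQ)$ \cite{Rob}. This implies that $R_v$ is not identically zero \cite[\S11]{GQT}. At a real place the two matrix coefficients in $R_v$ are proportional, so $R_v\neq0$. The $L$-value does not vanish. Thus some $\Theta(\varphi,f)$ is nonzero, and we conclude by Lemma \ref{Lem:pic}.
\end{proof}

\subsection{A sum of two Euler products}

For $\vartheta\in\{1,\eta\}$ and $g\in G^*(\A)$ set
$$
\Phi^\vartheta(g)=\int_\Delta r(g)\varphi(0,u)\,\vartheta(u)\,du .
$$
Under an upper triangular matrix with diagonal $(a,d)$, the function $\Phi^1$ transforms by $\chi(a)|a/d|_E^{1/2}$ and $\Phi^\eta$ transforms by $\chi(d)|a/d|_E^{1/2}$. Choose a positive smooth function $\delta=\prod_w\delta_w$ on $\GL_2(\A_E)$ which transforms by $|a/d|_E^{1/2}$. We require $\delta_w$ to be the standard spherical function unless $w$ lies above $S_f$. With $\gamma$ running over $\SL_2(E)$ modulo its Borel subgroup, define
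$$
\cE(g,s)=\frac12\sum_\gamma(\Phi^1+\Phi^\eta)(\gamma g)\,\delta(\gamma g)^s,\qquad
\cE_u(g,s,\varphi)=\sum_\gamma r(\gamma g)\varphi(0,u)\,\delta(\gamma g)^s .
$$
Fourier inversion on $\Delta/\Delta_k$ gives
\begin{equation}\label{average}
\cE(g,s)=\text{the average over }t\in[T]\text{ of }\ \frac12\sum_{u\in\Delta_k}\cE_u(g,s,t\varphi).
\end{equation}
If $\det g_\infty$ is totally positive, only totally positive $u$ contribute. Each $\cE_u$ is then an incoherent Hilbert Eisenstein series of weight one, as in \cite{BKY}. Hence $\cE(g,0)=0$. Put
$$
J(\varphi,f)=\int_{[\PGL_2]}\cE'(g,0)\overline{f(g)}\,dg .
$$
Write $\Phi=\Phi^1$, let $\Phi'$ be the analogous function for $\varphi'$, and set
\begin{gather*}
\langle\Phi_v,\Phi_v'\rangle=\int_{E_v}\Phi_v(\mathbf wn(b))\overline{\Phi_v'(\mathbf wn(b))}\,db,\\
I_v=\int_{\PGL_2(k_v)}\langle g\Phi_v,\Phi'_v\rangle\overline{\langle gf_v,f'_v\rangle}\,dg .
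\end{gather*}
The product of the Harish-Chandra functions of $\PGL_2(E_v)$ and $\PGL_2(k_v)$ is integrable on $\PGL_2(k_v)$. It dominates the integrand of $I_v$, even when the sections are replaced by their absolute values. This justifies the changes in the order of integration below.

\begin{Prop}\label{Prop:analytic}
The number $J(\varphi,f)$ is independent of $\delta$, and is unchanged if $\varphi$ and $f$ are translated by the same element of $\GL_2(\A_f)$. Furthermore
$$
J(\varphi,f)\overline{J(\varphi',f')}=\frac{(L^S)''(1/2,\pi_K)}{4\,\zeta_k^S(2)\,L^S(1,\sigma,\Ad)\,L^S(1,\eta_K)^2}\prod_{v\in S}I_v .
$$
\end{Prop}

\begin{proof}
Let $\Phi_s$ be any holomorphic section which transforms like $\Phi\delta^s$ and is spherical outside $S$. Let $\mathcal Z(\Phi_s,f)$ be the integral of its Eisenstein series against $\bar f$ over $[\PGL_2]$. The group $\PGL_2(k)$ has two orbits on $\mathbb P^1(E)$. The closed one contributes nothing, as $f$ is cuspidal. The open one has a representative $\gamma_0$ with stabilizer $T'=E^\times/k^\times$, and $\Phi_s(\gamma_0\,\cdot)$ transforms under $T'$ by a Galois conjugate $\chi'$ of $\chi$. Thus
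$$
\mathcal Z(\Phi_s,f)=\int_{T'(\A)\backslash\PGL_2(\A)}\Phi_s(\gamma_0g)\overline{\Lambda(gf)}\,dg,\qquad \Lambda(f)=\int_{[T']}f\chi' .
$$

Identify $E^2$ with $M_2(k)$ using $\gamma_0$. Near $s=0$, each local factor of $\Phi_s(\gamma_0g)$ is a combination, with holomorphic coefficients, of Godement sections
$$
\eta(\det g)|\det g|^{s+1}\int_{E_v^\times}\Psi(eg)\chi(e)|e|_E^{s+1}\,d^\times e .
$$
For such a section the integral over $T'(k_v)\backslash\PGL_2(k_v)$ folds into the Godement-Jacquet integral of $\Psi$ for $\overline\sigma_v\otimes\eta_v=\sigma_v$ at $s+1/2$. This is holomorphic for $\mathrm{Re}(s)>-1/2$. Taking for $\Psi$ the characteristic function of $M_2(\co_v)$ outside $S$, we find
\begin{equation}\label{Euler}
\mathcal Z(\Phi_s,f)=\frac{L^S(1,\eta_{E/k})}{\zeta_k^S(2)}\cdot\frac{L^S(s+1/2,\sigma)}{L^S(s+1,\chi)}\cdot\mathcal Z_S(\Phi_s,f).
\end{equation}
The first factor is a volume, and $\mathcal Z_S$ is the integral over the places in $S$. Since $L(1/2,\sigma)=0$, the derivative $\mathcal Z'(\Phi_0,f)$ at $s=0$ depends only on $\Phi_0$ and $f$. It is therefore invariant under simultaneous translation.

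The term $\Phi^\eta$ gives a second Euler product, with $\overline\sigma$ in place of $\sigma$. We compare the two using the functional equation. The Eisenstein series of $\Phi^\eta\delta^s$ equals that of its image $\Phi^*_{-s}$ under the intertwining operator, and $\Phi^*_s$ transforms like $\Phi\delta^s$. As $\cE(g,0)=0$, the Eisenstein series of $\Phi+\Phi^*_0$ vanishes. The two summands of its constant term transform by characters which differ by $\eta\circ\det$, so $\Phi_0^*=-\Phi$. Hence
$$
J(\varphi,f)=\tfrac12\big(\mathcal Z'(\Phi,f)-\mathcal Z'(\Phi_0^*,f)\big)=\mathcal Z'(\Phi,f).
$$
This proves the first two claims.

Waldspurger's formula \cite{Wal} reads
$$
\Lambda(f)\overline{\Lambda(f')}=\frac{\zeta_k^S(2)\,L^S(1/2,\sigma_E\otimes\chi)}{2\,L^S(1,\sigma,\Ad)\,L^S(1,\eta_{E/k})^2}\prod_{v\in S}\int_{T'(k_v)}\langle tf_v,f'_v\rangle\chi'(t)\,dt .
$$
For imaginary $s$, insert this into $\mathcal Z_S(\Phi_s,f)\overline{\mathcal Z_S(\Phi'_s,f')}$. At each $v\in S$ there are two integrals over $T'\backslash\PGL_2$ and one over $T'$. One of the former combines with the latter to give an integral over $\PGL_2(k_v)$. The other runs over the open orbit in $\mathbb P^1(E_v)$ and gives the invariant pairing of the two sections. The measures match up to constants with product one, since all come from gauge forms. The resulting local integral tends to $I_v$ as $s\to0$. Now use (\ref{Euler}), divide by $|s|^2$, and let $s\to0$. By (\ref{factor}) and (\ref{induced}) we have $L(s,\chi)=L(s,\eta_K)$ and
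$$
2\,|(L^S)'(1/2,\sigma)|^2\,L^S(1/2,\sigma_E\otimes\chi)=(L^S)''(1/2,\pi_K),
$$
which gives the stated formula.
\end{proof}

\begin{Lem}\label{Lem:seesaw}
We have $\prod_{v\in S}I_v=\prod_{v\in S}\int_{T(k_v)}R_v(t\varphi)\,dt$.
\end{Lem}

\begin{proof}
Over the invertible elements of $E$, the map $(x,u)\mapsto uq(x)$ makes $\cV$ a $T$-torsor. Let $O_\varphi(\alpha)$ be the integral of $\varphi_v$ over the fiber above $\alpha\in E_v^\times$. Up to constants with product one, the measure on $\cV(k_v)$ is $dt\,d\alpha$. Therefore
$$
\int_{T(k_v)}\langle t\varphi_v,\varphi'_v\rangle\,dt=\int_{E_v}O_\varphi(\alpha)\overline{O_{\varphi'}(\alpha)}\,d\alpha .
$$
The Weil index of $uq$ is $\eta(u)$ times that of $q$, and $\eta(u)$ is a fixed sign times $\chi(uq(x))$. So $b\mapsto\Phi_v(\mathbf wn(b))$ is, up to a fixed root of unity, the Fourier transform of $\chi O_\varphi$. By Plancherel's formula the last display equals $\langle\Phi_v,\Phi_v'\rangle$. Apply this to $r(g)\varphi_v$ and integrate over $g$.
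\end{proof}

\section{Heights of theta lifts}

\subsection{Places of bad reduction}

For finite $v$, call $\varphi_v\in\cS_v$ \emph{regular} if the following holds at each place $w\mid v$ of $E$ which does not split in $M$: we have $\varphi_v(x,u)=0$ whenever the component $x_w\in V_w=V\otimes_EE_w$ is zero.

\begin{Lem}\label{Lem:regular}
The $\SL_2(k_v)$-translates of regular functions span $\cS_v$.
\end{Lem}

\begin{proof}
Fix the class of $u$, and let $g_1,g_2,g_3$ be $1,\mathbf w,\mathbf wn(1)$. The three functionals $\varphi\mapsto r(g_i)\varphi(0)$ on the Schwartz space of $V_w$ are linearly independent. That space is therefore spanned by functions killed by two of them. There are at most two places $w$, and any two pairs of indices meet. So some $r(g_i)$ carries a tensor product of such functions to a regular one.
\end{proof}

\begin{Lem}\label{Lem:HT}
Let $v\in S_f$, let $\varphi_v$ be regular and $U_v$-invariant, and let $\tau$ be supersingular. There is a closed subset of $X_U(\bar k_v)$, disjoint from the closure of $\cC$, which contains the support of $Z(a,r(d(c))\varphi_v\otimes\varphi^v)$ for all $a$, all $c\in k_v^\times$, and all $U^v$-invariant $\varphi^v$.
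\end{Lem}

\begin{proof}
For $y\in X(\bar k_v)$, an open subgroup of $\Gal(\bar k_v/k_v)$ acts on $y$ through a homomorphism $\rho_y$ to $U$. Apply \cite[\S III.3]{Sch} to the abelian varieties of \S\ref{SS:models}. Their Hodge-Tate filtrations define a continuous map $\ell$ from $X(\bar k_v)$ to the space of isotropic lines in $V_v\otimes_{k_v}\C_p$, with $\ell(yh)=h_v^{-1}\ell(y)$. The line $\ell(y)$ is the weight one space of a cocharacter of $\SO(V)$ with weights $1,0,0,-1$. The image of this cocharacter in $G$ lies in the Zariski closure of every open subgroup of the image of $\rho_y$.

Let $\Omega$ be the set of isotropic lines orthogonal to some $x$ with $\varphi_v(x,\cdot)\neq0$. These $x$ are nonzero and span a compact set of lines, so $\Omega$ is closed. It is also $U_v$-stable. If $y$ lies above one of the divisors in the statement, then (\ref{monodromy}) shows that the cocharacter fixes such an $x$. Hence $\ell(y)\in\Omega$.

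On the other hand $\rho_P$ takes values in $M^1(E_w)$, so $\ell(P)$ is an eigenline of $M$ in $V_w\otimes\C_p$. As $M_w$ is a field, a vector $x\in V_v$ with $x_w\ne0$ has a nonzero component in each such eigenline. So $\ell(P)\notin\Omega$. The sets $\ell^{-1}(\Omega)$ and $\ell^{-1}(U_v\ell(P))$ are thus closed, disjoint and $U$-stable. Their images in $X_U(\bar k_v)$ are closed and disjoint, and the second contains $\cC$.
\end{proof}

\begin{Prop}\label{Prop:bad}
Let $\varphi_S=\bigotimes_{v\in S_f}\varphi_v$ be $U$-invariant and regular at every place. Let $\mathrm{Div}$ be the $\T^S$-module spanned by all the divisors $Z(a,r(d(c))\varphi_S\otimes\varphi^S)$ on $X_U$. There is a $\st\in1+\mathfrak m$ with the following property. For every $D\in\mathrm{Div}$ the class of $\st D$ lies in $\cP$, and at each $v\in S_f$ the divisor $\st D$ has a N\'eron function $\Xi_v$ with $(\se\,\Xi_v)(Y_K)=0$ for every $\se\in\T^S$.
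\end{Prop}

\begin{proof}
Fix $v\in S_f$ and $\tau$. Consider the functions in $\mathcal G_v$ whose divisor lies in $\mathrm{Div}$. We claim that their restrictions to $\cC$ form a finite dimensional $\T^S$-module $\mathcal A_\tau$ of tame functions.

Suppose $\tau$ is not supersingular. By Lemma \ref{Lem:ordinary} the restriction depends only on the vertical part of the Cartier divisor on $\cX_v$. There are finitely many vertical components, and tameness follows as for the zero divisor.

Suppose $\tau$ is supersingular. By Lemma \ref{Lem:HT} we may cover the compact closure of $\cC$ by finitely many closed polydiscs which miss all the divisors in $\mathrm{Div}$. We take them so small that each specializes to a single point of $\cX_v$. On such a polydisc the Green function is a linear combination of functions $\log|f|$ with $f$ a unit. A unit on a polydisc has constant absolute value, which proves the claim.

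Finitely many $\tau$ suffice to account for all the conjugates in $Y_K$. Choose $\st\in1+\mathfrak m$ which maps each of the finite dimensional modules $\overline{\mathcal G}_v$ and $\mathcal A_\tau$ into its generalized eigenspace for $\mathfrak m$. If $\Xi\in\mathcal G_v$ is any Green function for $D$, then $\st\,\Xi$ is a N\'eron function for $\st D$. Lemma \ref{Lem:vanish} applies to the restriction of $\se\st\,\Xi$ to each $\cC$.
\end{proof}

\subsection{The remaining places}\label{SS:good}

Throughout \S\ref{SS:good} we assume that $\varphi$ is regular at every $v\in S_f$ and equals $\varphi_v^0$ outside $S$. We also assume that $S_f$ generates the narrow class group of $k$, and that some place of $E$ above $S_f$ does not split in $M$.

At any such nonsplit place $w$, the function $b\mapsto r(\mathbf wn(b))\varphi(0,u)$ on $E_w$ is the Fourier transform of a locally constant function with compact support in $E_w^\times$. It thus has compact support, and we choose $\delta_w$ so that $\delta_w(\mathbf wn(b))=1$ on that support.

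For any place $w$ of $E$ which does not split in $M$, let $V^{(w)}$ be the hermitian line over $M$ which differs from our incoherent collection exactly at $w$. Suppose $\tau:\bar k\to\C$ induces the real places $v$ of $k$ and $w$ of $E$. By \cite{MS} (see \cite[\S2]{BKY}), the conjugate of $X_U$ by $\tau$, with its Hecke action and special divisors, is the surface attached to $V^{(w)}$. The point $\tau P$ is given by the negative plane $V^{(w)}_w$. On this surface we have a theta series $\theta^v$ and, for $a\ne0$, Kudla's Green function \cite{Ku2}
$$
\Xi_v(a,g,\varphi)=\frac{W_a(g_\infty)}2\sum_{\substack{\xi=(x,u),\ Q(\xi)=a\\ u(z,\bar z)<0}}r(g_f)\varphi(h^{-1}\xi)\cdot\Gamma\big(0,4\pi y_v|uQ(x_z)|\big).
$$
Here $y_v=\mathrm{Im}(g_vi)$, $\Gamma(0,\cdot)$ is the incomplete gamma function, and $x_z$ is the projection of $x$ to the real plane of $z$. With $Z=Z(a,r(g_f)\varphi)$ it satisfies
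\begin{equation}\label{Green}
2\,dd^c\,\Xi_v(a,g,\varphi)+W_a(g_\infty)\delta_Z=\theta^v_a(g,\varphi).
\end{equation}
For finite $v\notin S$ set $\Xi_v(a,g,\varphi)=W_a(g_\infty)\Xi_{Z,v}$.

\begin{Prop}\label{Prop:good}
Suppose $g\in\GL_2(\A)$ has totally positive $\det g_\infty$ and has the form $d(c)$ at the places of $S_f$. Then the constant term of $\cE'(g,0)$, as an automorphic form on $\GL_2(\A)$, vanishes at $g$. For $a\in k^\times$ its $a$-th Fourier coefficient is
$$
-4\sum_{v\notin S_f}\Xi_v(a,g,\varphi)(Y_K).
$$
\end{Prop}

\begin{proof}
Both sides transform in the same way under the center, the unipotent group, $d(k_+^\times)$, $\SO(2)$ and the maximal compact subgroup outside $S$. By the assumption on the class group we may take $g_v=1$ for $v\notin S$.

We compare the two sides term by term in (\ref{average}), taking $t\in T(\A^S)$ and $u$ totally positive. The factor $1/2$ there accounts for $(x,u)\sim(-x,u)$. Rescale $q$ by $u$ and put $\varphi_1=r(d(c))t\varphi(\cdot,u)$. Unless it is zero, $\varphi_1$ is the characteristic function of a self-dual $\co_M$-lattice outside $S$. We must compare $\cE_u'$ with Kudla's divisor, formed by summing $\varphi_1$ over all $x$ with $Q(x)=a$, on the Shimura variety of $\SO(V)$. The divisor is evaluated on the conjugates of the $M^1(\A_f)$-orbit of $P$.

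The $a$-th coefficient is the sum of the coefficients $\cE'_{u,\alpha}$ over $\alpha\in E$ of trace $a$. At a nonsplit place above $S_f$, our choice of $\delta$ makes each local Whittaker function equal to its value at $s=0$ times an exponential in $s$. By regularity it vanishes for $\alpha=0$, and so does the section itself. Hence $\cE_{u,0}=0$ for all $s$. For $\alpha\ne0$, the Whittaker function vanishes at $s=0$ at each of the odd number of places which do not represent $\alpha$. So $\cE'_{u,\alpha}=0$ unless there is exactly one such place $w$, and $w$ does not lie above $S_f$.

In that case let $N(\alpha)$ be the average over $t_1\in[M^1]$ of
$$
\sum_{x\in V^{(w)},\ q(x)=\alpha}\varphi_1(t_1^{-1}x).
$$
If $w$ is finite, the factor of $\varphi_1$ at $w$ is replaced here by the characteristic function of the vectors of integral norm. By the Siegel-Weil formula, the coherent Eisenstein series of $V^{(w)}$ has coefficient $2N(\alpha)$. The local Whittaker functions computed in \cite{BKY} and \cite[\S\S6--7]{AGHM} then give
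\begin{equation}\label{coefficient}
\cE'_{u,\alpha}=-N(\alpha)W_a(g_\infty)\cdot
\begin{cases}(1+\ord_w\alpha)\log\Nm\,w&w\text{ finite}\\ 2\,\Gamma(0,4\pi y_v|\alpha_w|)&w\text{ infinite.}\end{cases}
\end{equation}
If $a=0$ then $N(\alpha)=0$, because $V^{(w)}$ is anisotropic over $k$. This proves the claim about the constant term.

If $v$ is infinite, half of the conjugates of $P$ induce a given place $w\mid v$. By its definition, the Green function contributes $\frac14N(\alpha)W_a(g_\infty)\Gamma(0,4\pi y_v|\alpha_w|)$ for each $\alpha$. This is $-1/4$ times (\ref{coefficient}).

Now let $v\notin S$ be finite. Let $\cX'$ be the smooth projective canonical model for the preimage of $\mathrm{Res}_{k/\Q}\SO(V)$ in the spinor similitude group of $(V,\Tr_{k/\Q}Q)$. It maps to our model, and also to the model of \cite{AGHM}, which carries divisors defined by special endomorphisms. Neither kind of special divisor has a vertical component on $\cX'$. Along such a component an open subgroup of the geometric $\ell$-adic monodromy group would fix a nonzero vector, whereas by smoothness and properness that group is the same as on the generic fiber. So $\Xi_{Z,v}$ is computed by lifting the special endomorphisms whose $k$-valued norm is $a$.

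Embeddings $\tau$ which are not supersingular contribute nothing, by Lemma \ref{Lem:ordinary}. For supersingular $\tau$ inducing $w$ we use three results of \cite[\S7]{AGHM}.
\begin{enumerate}
\item The special quasi-endomorphisms of the reduction of $Pt_1$ form the space $V^{(w)}$, with realizations away from $w$ given by $t_1^{-1}$.
\item Those integral at $p$ have $q(x)$ integral at $w$ and lie in the self-dual lattices at the other places above $p$, and conversely.
\item Such an $x\neq0$ lifts along the CM point exactly to length $(1+\ord_wq(x))/2$.
\end{enumerate}
These statements do not involve the level at $S$. The proportion of the conjugates of $P$ which induce $w$ is $[E_w:k_v]/2$, and each unit of length contributes $\log\Nm\,v$. The total for $\alpha$ is $\frac14N(\alpha)W_a(g_\infty)(1+\ord_w\alpha)\log\Nm\,w$. This is again $-1/4$ times (\ref{coefficient}).
\end{proof}

\subsection{The main results}

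\begin{Thm}\label{Thm:linear}
For all $\varphi\in\cS$ and all $f\in\sigma$ of weight two,
$$
\hgt_K\big(\Theta(\varphi,f)\big)=-\tfrac14J(\varphi,f).
$$
\end{Thm}

\begin{proof}
Choose $S$ as in \S\ref{SS:good}. Both sides are invariant under simultaneous translation of $\varphi$ and $f$, by Proposition \ref{Prop:analytic}. By Lemma \ref{Lem:regular} we may therefore assume that $\varphi$ is a pure tensor, regular at every $v\in S_f$. We shrink $U$ at $S$ accordingly. Take $\st$ as in Proposition \ref{Prop:bad}. Take $\se$ as in (\ref{e}), with $\mathfrak l$ above a rational prime $p_0$ which splits completely in $M$. Let $\st'$ correspond to $\se\st$ under (\ref{Hecke}).

Apply $\st'$ to the identity of Proposition \ref{Prop:good}. On the geometric side this replaces $\varphi$ by $\se\st\varphi$. Put $D=Z(a,r(g_f)\varphi)\in\mathrm{Div}$. We compare the result with the sum (\ref{height}) for the divisor $\st D$, one place at a time.

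The places of $S_f$ contribute zero to (\ref{height}), by Proposition \ref{Prop:bad}. For finite $v\notin S$ we have $\Xi_{\se\st D,v}(Y_K)=(\se\,\Xi_{\st D,v})(Y_K)$. If $v\nmid p_0$ this holds because $\se$ is an \'etale correspondence on the model. If $v\mid p_0$ both sides vanish by Lemma \ref{Lem:ordinary}.

Let $v$ be infinite. For a closed $(1,1)$-form $\theta$, let $\mathsf G\theta$ be the smooth function with mean zero on each component such that $\theta-2dd^c\mathsf G\theta$ is harmonic. Because of the factor $\se$, the function $\Xi_v(a,g,\se\st\varphi)$ also has mean zero on each component. By (\ref{Green}),
$$
\Xi_v(a,g,\se\st\varphi)=W_a(g_\infty)\,\se\,\Xi_v+\mathsf G\theta_a^v(g,\se\st\varphi),
$$
where $\Xi_v$ is a Green function for $\st D$ with harmonic curvature.

All constant terms vanish. Summing over $a$ therefore gives
$$
-\tfrac14\,\st'\cE'(g,0)=\hgt_K\big([\theta(g,\se\st\varphi)]\big)+\sum_{v\mid\infty}\mathsf G\theta^v(g,\se\st\varphi)(Y_K)
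$$
for $g$ as in Proposition \ref{Prop:good}. Each term is a continuous function of moderate growth on $\GL_2(k)\backslash\GL_2(\A)$, and such $g$ are dense by weak approximation. So the identity holds for all $g$.

Integrate against $\bar f$. The left side gives $-\frac14J(\varphi,f)$, and the first term on the right gives $\hgt_K(\Theta(\varphi,f))$. For each infinite $v$, the integral of $\mathsf G\theta^v\cdot\bar f$ is a smooth function on the conjugate surface. It is killed by $\mathfrak m$ because of (\ref{Hecke}), so it is zero by Lemma \ref{Lem:pic}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{BT}]
Both sides come from hermitian forms on $\cP$. By Proposition \ref{Prop:Rallis} it suffices to compare these forms on $\cL=\Theta(\varphi,f)$ and $\cL'=\Theta(\varphi',f')$ for pure tensors. Theorem \ref{Thm:linear} and Proposition \ref{Prop:analytic} give
$$
\hgt_K(\cL)\overline{\hgt_K(\cL')}=\frac{(L^S)''(1/2,\pi_K)}{64\,\zeta_k^S(2)\,L^S(1,\sigma,\Ad)\,L^S(1,\eta_K)^2}\prod_{v\in S}I_v .
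$$
The group $\prod_{v\notin S}T(\co_v)$ has volume $L^S(1,\eta_K)^{-1}$. So Proposition \ref{Prop:Rallis} and Lemma \ref{Lem:seesaw} give
$$
\int_{T_S}(t\cL,\cL')\,dt=\frac{L^S(1,\sigma,\Ad\otimes\eta)}{8\,\zeta_k^S(2)\,\zeta_F^S(2)\,L^S(1,\eta_K)}\prod_{v\in S}I_v .
$$
Now use $L(s,\pi,\Ad)=L(s,\sigma,\Ad)L(s,\sigma,\Ad\otimes\eta)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{BC}]
As the weight is even, the central character of $\sigma$ cuts out a totally real field $F$. A holomorphic form of weight two is not induced from $F$, so $\sigma$ is not self-dual. If $k=\Q$, then \cite[Theorem A]{FH} provides a real quadratic field $k_1\neq F$ with $L(1/2,\sigma\otimes\eta_{k_1/\Q})\ne0$. Base change to $k_1$ multiplies $L'(1/2,\sigma)$ by this value. So we may assume $k\ne\Q$.

Let $B_0$ be ramified at the real places other than $\iota$ and, if parity requires it, at one prime inert in $F$. Then $B$ is a division algebra which splits at every finite place, and the proof of Proposition \ref{Prop:Rallis} shows that $\cP\cong\pi_f$.

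Consider CM extensions $K/F$ in which every prime where $\pi$ ramifies is split. At one further prime of $k$ which splits in $F$, require one of the two primes above it to split in $K$ and the other to be inert. Then $K$ embeds in $B$ and is not Galois over $k$. The root number of $\pi_K$ is $(-1)^{[F:\Q]}=1$, and that of $\pi$ is $1$ by (\ref{factor}). By \cite[Theorem B]{FH} we may choose $K$ with $L(1/2,\pi\otimes\eta_K)\neq0$.

At every finite place either $K$ splits or $\pi$ is unramified. So the local toric integrals are not identically zero \cite{Wal}, and the integral in Theorem \ref{BT} is nonzero for some $\cL$. Finally $L''(1/2,\pi_K)=2|L'(1/2,\sigma)|^2L(1/2,\pi\otimes\eta_K)$.
\end{proof}

\end{document}
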